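\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\GF}{\operatorname{GF}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\br}[1]{\overline{#1}}

\theoremstyle{plain}
\newtheorem{bigTheorem}{Theorem}
\renewcommand{\thebigTheorem}{\Alph{bigTheorem}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}{Claim}
\theoremstyle{definition}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\newtheorem*{Definition}{Definition}

\begin{document}

\title{Coprime action on fusion systems with nilpotent fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

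\begin{abstract}
Wang and Chen showed that a finite group is solvable if it admits a coprime group of automorphisms whose fixed point subgroup is nilpotent. Their proof rests on the Classification of Finite Simple Groups and gives no information about exotic fusion systems. We prove the corresponding theorem for all saturated fusion systems, at every prime: a system admitting a coprime action with nilpotent fixed points is the fusion system of a solvable group. The Classification is not used, and the case $p=2$ removes it from the theorem for groups as well.
\end{abstract}

\maketitle

\section{Introduction}

Thompson \cite{T1} proved that a finite group with a fixed point free automorphism of prime order is nilpotent. This led to the conjecture, usually attributed to him, that $G$ is solvable whenever $A$ acts coprimely on $G$ and $C_G(A)$ is nilpotent. Local analysis settled various special cases, for instance in \cite{Mar}. The general case was obtained by Wang and Chen \cite{WC} from the Classification of Finite Simple Groups. See also Rowley \cite{Row} for fixed point free actions.

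Much less has been known for saturated fusion systems, where there is no classification to appeal to. Gonz\'alez-S\'anchez, Ruiz and Viruel \cite{GRV} extended Thompson's original theorem. They showed that a saturated fusion system with a fixed point free automorphism of prime order is nilpotent, assuming that it is $\Sym(4)$-free when $p=2$. They do not require the action to be coprime. Here we settle the problem for arbitrary coprime operator groups with nilpotent fixed points. All groups are finite, and our terminology for fusion systems follows \cite{AKO}.

\begin{Definition}
Let $\F$ be a fusion system over the $p$-group $S$. A group $A$ \emph{acts on $\F$} if it acts on $S$ by fusion preserving automorphisms. It \emph{acts coprimely} if moreover $|A|$ is coprime to $p$ and to $|\Aut_\F(P)|$ for all $P\le S$.
\end{Definition}

\begin{Definition}
An action of $A$ on $\F$ has \emph{nilpotent fixed points} if
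\[
C_P(A)\rtimes C_{\Aut_\F(P)}(A)
\]
is nilpotent for every $A$-invariant $P\le S$.
\end{Definition}

\noindent Suppose that $A$ acts coprimely on a group $G$, that $C_G(A)$ is nilpotent and that $S\ne1$ is an $A$-invariant Sylow subgroup of $G$. Then $A$ acts coprimely on $\F_S(G)$ with nilpotent fixed points. An automorphism that is fixed point free in the sense of \cite{GRV} is one for which all the displayed groups are trivial.

\begin{bigTheorem}\label{A}
Let $p$ be a prime and $\F$ a saturated fusion system over a $p$-group. If some group acts coprimely on $\F$ with nilpotent fixed points, then $\F$ is the fusion system of a solvable group.
\end{bigTheorem}

\noindent In particular, no exotic fusion system admits such an action. Theorem~\ref{A} is derived from the next two results.

\begin{bigTheorem}\label{B}
Let $A$ act coprimely on the saturated fusion system $\F$ over the $p$-group $S$. Suppose that:
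\begin{itemize}
\item[(H1)] $\Aut_\F(P)$ is a $p$-group for every $P\le C_S(A)$.
\item[(H2)] $\Aut_\F(P)$ is solvable for every $A$-invariant $P\unlhd S$.
\end{itemize}
Then $\F$ is the fusion system of a solvable group.
\end{bigTheorem}

\begin{bigTheorem}\label{C}
Let $A$ act coprimely on the group $G$. If $C_G(A)$ is the direct product of a $2$-group and a group of odd order, then $G$ is solvable.
\end{bigTheorem}

\noindent The statement of Theorem~\ref{C} can be read off from the Classification, as in \cite{WC}. We deduce it instead from Theorem~\ref{B}, the Odd Order Theorem and Goldschmidt's $2$-fusion theorem \cite{Gol}. Thus nothing in this paper depends on the Classification or on a $K$-group hypothesis.

The proof of Theorem~\ref{B} has two halves. In \S\ref{solv} we find one subgroup that is normal in all the constrained $A$-invariant local subsystems over $S$. This adapts the argument of Meierfrankenfeld and Stellmacher that Flavell \cite{F1,F2} applied to primitive pairs, together with Thompson's use of abelian subgroups of almost maximal order \cite{T2}. Flavell excludes offenders from the intersection of the $A$-invariant Sylow subgroups, whereas we need to exclude them from a whole Sylow subgroup.

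These local subsystems need not generate $\F$, as the $2$-fusion system of $\operatorname{L}_2(17)$ shows. So in \S\ref{push} we prove a pushing up theorem with operators, using the Local $C(G,T)$ Theorem of Bundy, Hebbinghaus and Stellmacher \cite{BHS}. Its closest predecessors are due to Aschbacher \cite{Asc}, for systems of characteristic $2$-type, and Henke \cite{Hen}, for minimal systems. From \cite{Hen} we take the idea of choosing a subgroup whose normalizer is maximal with respect to its Thompson subgroup. In both those papers every local subsystem is constrained. We have no such information about the local subsystems that are not $A$-invariant.

We do not know whether (H2) can be omitted from Theorem~\ref{B} if one asks only that $\F$ be constrained.

\section{Preliminaries}

We use the elementary theory of coprime action \cite[Chapter~8]{KS} without comment. In particular, invariant Sylow subgroups exist and fixed points cover fixed points of quotients. We also use Glauberman's Lemma: if $A$ acts coprimely on $G$, and $GA$ acts on a set on which $G$ is transitive, then $A$ fixes a point. A group $H$ has \emph{characteristic $p$} if $C_H(O_p(H))\le O_p(H)$.

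Let $P$ be a $p$-group. Write $\Omega(P)=\Omega_1(Z(P))$. Let $\A(P)$ be the set of elementary abelian subgroups of $P$ of the largest order $m(P)$, and put
\[
J(P)=\gen{\A(P)},\qquad B(P)=C_P(\Omega(J(P))).
\]
We compare $p$-groups by the lexicographic order on the triples $(m(P),|J(P)|,|B(P)|)$, writing $\preceq$ and $\prec$. If $P\le P_1$ then $P\preceq P_1$, and the triples agree exactly when $B(P)=B(P_1)$. Let $P\le S$ with $S$ a $p$-group. Since normalizers grow in $S$, we have:
\begin{itemize}
\item If $B(P)\ne B(S)$ then $P\prec N_S(B(P))$.
\item If $J(P)\ne J(S)$ then some $X\in\A(N_S(J(P)))$ is not contained in $J(P)$, and then $P\prec J(P)X$.
\end{itemize}

A saturated fusion system is \emph{solvable} if factoring out $O_p$ repeatedly leads to the system over the trivial group. Solvable systems are constrained \cite{Cra}. A constrained system has a \emph{model}, that is, it is the fusion system of a group of characteristic $p$ \cite{AKO}.

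The next two theorems are proved in \cite{BHS} without the Classification. The natural module for a symmetric group of odd degree consists of the even vectors of its permutation module over $\GF(2)$.

\begin{Theorem}[See \cite{BHS}]\label{minpar}
Let $L$ be a group of characteristic $p$ whose Sylow $p$-subgroup $T$ lies in a unique maximal subgroup. Suppose that neither $\Omega(T)$ nor $B(T)$ is normal in $L$. Put $Y=\Omega(O_p(L))$ and $\br L=L/C_L(Y)$. Then
\[
1\ne\br{\gen{J(T)^L}}=E_1\times\dots\times E_r,
\]
where $T$ permutes the $E_i$ transitively, and either $E_i\cong\SL_2(p^n)$, or $p=2$ and $E_i\cong\Sym(2^n+1)$. Moreover, $Y/C_Y(E_1\cdots E_r)$ is the direct sum of $r$ submodules, the $i$th being natural for $E_i$ and trivial for the other factors.
\end{Theorem}

\begin{Theorem}[See \cite{BHS}]\label{cgt}
Let $G$ be a group of characteristic $p$ with Sylow $p$-subgroup $T\ne1$. Then $G$ is generated by the normalizers of the nontrivial characteristic subgroups of $T$ together with a $G$-invariant set of pairwise commuting subnormal subgroups $G_i=O^p(G_i)$. For each $i$, with $P=O_p(G_i)$, one of the following holds:
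\begin{enumerate}
\item[(a)] $G_i$ has exactly one noncentral chief factor in $P$.
\item[(b)] $p=3$; $G_i/P\cong O^3(\SL_2(3^n))$; $P'=\Phi(P)=Z(G_i)$ has order $3^n$; and $P/Z(P)$ and $Z(P)/\Phi(P)$ are natural modules.
\end{enumerate}
\end{Theorem}

\begin{Lemma}\label{dih}
Let $X$ be a $2$-group, $z\in Z(X)$ an involution and $n\ge2$. Let $\mathcal D$ be the set of normal subgroups $P$ of $X$ with the following properties:
\begin{itemize}
\item $P$ is dihedral of order $2n$, with $z$ in a cyclic subgroup $C_P$ of order $n$.
\item The elements of $P\setminus C_P$, called reflections, are conjugate in $X$.
\item $z\notin\Phi(C_X(v))$ for a reflection $v$.
\end{itemize}
For $P,P_1\in\mathcal D$, write $P\sim P_1$ if a reflection of $P$ and a reflection of $P_1$ have the same centralizer in $X$.
\begin{enumerate}
\item[(a)] If $P\not\sim P_1$, and $v\in P$ and $w\in P_1$ are reflections, then $PP_1=\gen{v,w}$ is dihedral of order $4n$ and $C_P=C_{P_1}=\gen{(vw)^2}$.
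\item[(b)] If $n\ge4$ then the equivalence relation $\sim$ has at most two classes.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a). Put $Q=C_X(v)$, so $|X:Q|=n$. As $z\notin\Phi(Q)$, the group $P_1\cap Q$ has no element of order $4$. If it contains a reflection $w_1$, then it equals $\gen{z,w_1}$ and $[w_1,Q]\le\gen z\cap\Phi(Q)=1$. This gives $C_X(w_1)=Q$, contrary to $P\not\sim P_1$. Hence $P_1\cap Q=\gen z$ and $X=QP_1$.

It follows that $P_1$ interchanges the two $P$-classes of reflections of $P$. The reflections of $P_1$ generate $P_1$ and are conjugate in $X$, so $w$ interchanges these classes. Thus $vv^w=(vw)^2$ generates $C_P$. By symmetry it generates $C_{P_1}$, and (a) follows.

(b). Let $u,v,w$ be reflections in three inequivalent members of $\mathcal D$. By (a) these members have a common cyclic subgroup $C$ of order $n$, and $u,v,w$ are central modulo $C$. Put $\sigma=uv$ and $\tau=uw$. Each of $\sigma^2$, $\tau^2$ and $(\sigma^{-1}\tau)^2$ generates $C$. Then $[\sigma,\tau]\in C\le Z(\gen{\sigma,\tau})$ and $[\sigma,\tau]^2=1$. Since $n\ge4$, we obtain $(\sigma^{-1}\tau)^2=\sigma^{-2}\tau^2[\sigma,\tau]\in\Phi(C)$, a contradiction.
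\end{proof}

\section{Elements with a small commutator}

We shall exploit (H1) in the following form.

\begin{Hypothesis}\label{hyp}
$A$ acts on the group $G$, and $V$ is a finite $\GF(p)[GA]$-module on which $G$ is faithful. The order of $A$ is coprime to $p|G|$. Every $p'$-element of $C_G(A)$ centralizes $C_V(A)$.
\end{Hypothesis}

\noindent Hypothesis~\ref{hyp} is in force for the whole of this section.

\begin{Lemma}\label{diag}
Let $1\ne x\in G$ be a $p'$-element. Neither of the following can occur.
\begin{enumerate}
\item[(a)] Some $A_0\le C_A(x)$ fixes a nonzero vector of $[V,x]$, and $x$ centralizes $[V,x]^a$ for all $a\in A\setminus A_0$.
\item[(b)] $V=U\oplus U'$, where $x$ normalizes $U$ and centralizes $U'$. Each $a\in A$ either centralizes $U$ and normalizes $U'$, or maps $U$ into $U'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a). Let $v$ be the vector, let $a_1,\dots,a_k$ be a right transversal to $A_0$ in $A$, and put $x_i=x^{a_i}$. Then $(x_i-1)(x_j-1)=0$ for $i\ne j$. Hence the $x_i$ commute and the sum of the spaces $[V,x_i]$ is direct. So $x_1\cdots x_k$ is a $p'$-element of $C_G(A)$ that moves $\sum v^{a_i}\in C_V(A)$, a contradiction.

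(b). Apply (a) with $A_0=N_A(U)$.
\end{proof}

Let $k$ be the algebraic closure of $\GF(p)$. A nilpotent $p'$-subgroup of $G$ acts on $V\otimes k$ by monomial matrices with respect to a suitable basis.

\begin{Lemma}\label{zs}
Let $x\in G$ be a $p'$-element that is irreducible on $Z=[V,x]$, where $|Z|=p^n$ and $n\ge2$. Suppose that $|A|$ is coprime to $p^n-1$, and that $p$ has order $n$ modulo some prime divisor $r$ of $|x|$. Then $|x|$ is coprime to $p^{n/d}-1$ for some common divisor $d$ of $n$ and $|A|$.
\end{Lemma}

\begin{proof}
Note that $r$ is odd. Let $y\in\gen x$ have order $r$. Then $y$ is irreducible on $Z=[V,y]$. After conjugating, $y$ lies in an $A$-invariant Sylow $r$-subgroup $D$ of $G$.

A nontrivial irreducible $D$-constituent of $V\otimes k$ has at least $n$ distinct Frobenius twists, all of which occur in $V\otimes k$. An $A$-conjugate of $y$ has just $n$ eigenvalues different from $1$, so it has at most one on each constituent. A nondiagonal monomial $r$-element has at least two. Hence the $A$-conjugates of $y$ are simultaneously diagonal, and they commute. In particular, if $Z^a\ne Z$ then $[Z^a,y]\le Z\cap Z^a=0$.

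Put $A_0=N_A(Z)$ and identify $Z$ with the field $\operatorname{End}_{\gen y}(Z)$. For $a\in A_0$, the element $y^a$ centralizes $C_V(y)$ and acts on $Z$ as a scalar of order $r$. So $A_0$ normalizes $\gen y$ and is semilinear on $Z$. By coprimeness, the group it induces on $Z$ is conjugate under scalars to a group of field automorphisms, of order $d$ say. It therefore fixes a nonzero vector of $Z$, and it centralizes each element of $\gen x$ whose order divides $p^{n/d}-1$. By Lemma~\ref{diag}(a), each such element is trivial.
\end{proof}

\begin{Lemma}\label{two}
Suppose that $p$ is odd and $|A|$ is coprime to $p^2-1$. Then $G$ contains no $2$-element $x$ such that $[V,x]$ is an irreducible $\gen x$-module of order $p$ or $p^2$.
\end{Lemma}

\begin{proof}
Otherwise we may take $x$ in an $A$-invariant Sylow $2$-subgroup $D$, with $x^2=1$ if $|[V,x]|=p$. Choose a monomial basis for $D$. Considering eigenvalues, each member of $x^A$ is either diagonal, or transposes two basis lines and fixes the remaining basis vectors. Two transpositions in a $2$-group are equal or disjoint.

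Join two members of $x^A$ if one of them does not centralize the commutator space of the other. If $|[V,x]|=p$, each connected component moves at most two basis vectors. The same holds if $|[V,x]|=p^2$. Indeed, each commutator space is then spanned over $k$ by two basis lines. If two such spaces shared exactly one line, that line would be defined over $\GF(p)$ and one of the two elements would be diagonal, contrary to irreducibility.

Let $D_1$ be generated by the component of $x$. Put $U=[V,D_1]$ and $U'=C_V(D_1)$. Since $|U|\le p^2$ and $|A|$ is coprime to $|\GL_2(p)|$, this contradicts Lemma~\ref{diag}(b).
\end{proof}

\begin{Corollary}\label{tori}
Let $q$ be a power of $p$ with $|A|$ coprime to $q^2-1$. No element $x\in G$ that is irreducible on $[V,x]$ satisfies any of the following:
\begin{enumerate}
\item[(a)] $p$ is odd or $q=8$; $|x|=q-1$; and $|[V,x]|=q$.
\item[(b)] $p=2$ and $q\ne8$; $|x|=q+1$; and $|[V,x]|=q^2$.
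\end{enumerate}
\end{Corollary}

\begin{proof}
If $p$ is odd and $q\le p^2$, apply Lemma~\ref{two} to the $2$-part of $x$. In the remaining cases Zsigmondy's Theorem allows us to use Lemma~\ref{zs}. For odd $p$, both $|x|$ and $p^{n/d}-1$ are even. For $q=8$ we have $n=3$ and $3\nmid|A|$, so $d=1$. In (b) write $q=2^f$. Then $n=2f$ and $d$ is odd, so $2^{f/d}+1$ divides both $q+1$ and $2^{n/d}-1$. Each case is contradictory.
\end{proof}

\section{Solvable local subsystems}\label{solv}

\begin{Theorem}\label{off}
Assume Hypothesis~\ref{hyp}, with $p\in\{2,3\}$ and $|A|$ coprime to $6$. Suppose that $G$ is solvable and $O_p(G)=1$. Let $B\ne1$ be an elementary abelian $p$-subgroup of $G$. Then:
\begin{enumerate}
\item[(a)] $|V:C_V(B)|>p|B|$.
\item[(b)] If $[V,B,B]=0$ then $|V:C_V(B)|>|B|^2$.
\end{enumerate}
\end{Theorem}

\begin{proof}
We begin with the case $|B|=p$, in which (a) implies (b). Suppose that $b$ has order $p$ and $|V:C_V(b)|\le p^2$. We may take $b$ in an $A$-invariant Sylow $p$-subgroup $S$. Choose an $SA$-invariant subgroup $M\le F(G)$ minimal with $[M,b]\ne1$. Then $M$ is an $r$-group for a prime $r\ne p$. The group $\gen{b^{SA}}$ centralizes $\Phi(M)$, and $M=[M,\gen{b^{SA}}]$. So $\Phi(M)\le Z(M)$ by the Three Subgroups Lemma. By a \emph{component} we mean a homogeneous component of the $M$-module $V$.

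Suppose that $b$ moves a component. This component must have order $4$ if $p=2$ and order $3$ if $p=3$. Also $b$ induces a single $p$-cycle on the components and centralizes those it fixes. Let $U$ be the sum of the $p$ components that are moved and $U'$ the sum of the rest. Then $[M,b]$ centralizes $U'$. Two $p$-cycles in a $p$-group have equal or disjoint supports, and $N_A(U)$ induces a $\{2,3\}$-group on $U$ and so centralizes it. This contradicts Lemma~\ref{diag}(b). Hence $b$ fixes every component.

Let $U$ be a component on which $[M,b]$ is nontrivial. Put $\br M=M/C_M(U)$, $d=\dim U$ and $e=\dim[U,b]\le2$. Note that $Z(\br M)$ is cyclic.

If $\br M$ is abelian then it has order $r$, and $b$ induces a nontrivial automorphism of the field generated by $\br M$. Then $e=d(p-1)/p$, so
\[
(p,d,e)=(2,2,1),\ (2,4,2)\ \text{or}\ (3,3,2).
\]
Suppose that $\br M$ is nonabelian. Then $b$ centralizes $\br M{}'$, and hence the cyclic group $Z(\br M)$. Choose $m\in M$ with $[\br m,b]\notin Z(\br M)$ and put $X=M\cap\gen{b,b^m}$. Then $\dim[U,X]\le2e$. Let $t$ be the order of the image of $X$ in $\br M/Z(\br M)$. As $b$ acts nontrivially on this image, $t\ge3$. The Brauer character of $U$ vanishes off $Z(\br M)$, and nonidentity elements of $Z(\br M)$ have no fixed points on $U$. Hence $d(1-1/t)\le2e$. Also $d$ is divisible by $r$ times the order of $p$ modulo $r$. It follows that
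\[
(p,r,d,e)=(2,3,6,2),\ (3,2,2,1)\ \text{or}\ (3,2,4,2).
\]
In the first of these cases $\br M$ has order $27$ and $\operatorname{End}_M(U)=\GF(4)$.

Next we show that $N_A(U)$ centralizes $U$. Suppose that $a\in N_A(U)$ induces an automorphism of prime order $s$. Then $s\ge5$. As $a$ normalizes $C_U(N_S(U))$, it is reducible on $U$. So either $d=6$, or $d=4$, $\dim C_U(a)=1$ and $(p,s)=(2,7)$ or $(3,13)$. In each case $a$ centralizes $\br M$. For $s=13$ this is because $|\br M|\le2^9$ and $2$ has order $12$ modulo $13$. If $d=4$ then $C_U(a)$ is a one-dimensional $M$-submodule of $U$, and if $d=6$ then $a$ acts as an element of $\GF(4)$. Both are impossible.

By Lemma~\ref{diag}(b), no nonidentity element of $M$ centralizes all the components other than $U$. Consequently $[M,b]$ is nontrivial on exactly two components $U_1,U_2$, and each has $e=1$ and $d=2$.

If $p=2$ then $U_1\not\cong U_2$ forces $M$ to induce a group of order $9$ on $U_1\oplus U_2$. This group is inverted by $b$, so it is also induced by $[M,b]$. Then some element of $[M,b]$ is nontrivial on $U_1$ alone, a contradiction. If $p=3$ then $M$ and $[M,b]$ both induce $Q_8$ on each $U_i$. Should $\{U_1,U_2\}$ meet its image under some $a\in A$ in exactly one component, $[[M,b],[M,b]^a]$ would be nontrivial on that component alone. So these pairs are equal or disjoint, and $U_1\oplus U_2$ contradicts Lemma~\ref{diag}(b). This settles the case $|B|=p$.

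Now let $B$ be a minimal counterexample to (a) or to (b), so $|B|>p$. There is a subgroup $B_1$ of index $p$ in $B$ such that $B$ does not centralize $N=C_{F(G)}(B_1)$. By the $P\times Q$-Lemma, $N$ is faithful on $V_1=C_V(B_1)$. Hence $V_1\ne C_V(B)$. In case (a), minimality gives $|V_1:C_V(B)|<p$, which is absurd.

In case (b) it gives $|V_1:C_V(B)|=p$, so $b\in B\setminus B_1$ is a transvection on $V_1$. Choose $m\in N$ with $[m,b]\ne1$. Then $\gen{b,b^m}$ induces $\SL_2(p)$ on $V_1$, acting naturally on a plane and trivially on a complement. So $N\cap\gen{b,b^m}$ contains an element $x$ of order $p+1$ such that $[V_1,x]$ is irreducible of order $p^2$. The $N$-module $[V,B_1]$ is centralized by $b$, hence by $b^m$ and $x$. The Three Subgroups Lemma yields $[V,x]\le V_1$, so $[V,x]=[V_1,x]$. This contradicts Corollary~\ref{tori}(b) if $p=2$ and Lemma~\ref{two} if $p=3$.
\end{proof}

\begin{Theorem}\label{W}
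Assume the hypotheses of Theorem~\ref{B}, with $S\ne1$ and $|A|$ odd. There exists $1\ne W\unlhd S$ such that $N_\F(U)\le N_\F(W)$ whenever $U\unlhd S$ is $A$-invariant and $N_\F(U)$ is constrained.
\end{Theorem}

\begin{proof}
Given $U$, let $H$ be a model for $N_\F(U)$ and put $Q=O_p(H)$. Then $Q$ is $A$-invariant, and $H/Z(Q)\cong\Aut_H(Q)$ is an $A$-invariant subgroup of $\Aut_\F(Q)$. By (H2), $H$ is solvable. We need a normal $p$-subgroup $W\ne1$ of $H$ that does not depend on $U$.

If $p\ge5$ then $H$ is $p$-stable and Glauberman's $ZJ$-Theorem \cite{Gla} provides one. If $p=2$ and $3$ divides $|A|$, then $H$ is a solvable $3'$-group, and Stellmacher \cite{Ste} gives a nontrivial characteristic subgroup of $S$ that is normal in every such $H$. So we may assume that $p\in\{2,3\}$ and that $|A|$ is coprime to $6$. Put $J=J(S)$ and
\[
W=\gen{\Omega(S)^{\Aut_\F(J)}}\le\Omega(J).
\]
Let $G_1$ be the group induced by $\Aut_\F(J)$ on $W$. Then $O_p(G_1)$ centralizes $\Omega(S)$ and its conjugates, so $O_p(G_1)=1$. By (H1) and (H2), Theorem~\ref{off} applies to $G_1$ and $W$.

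\setcounter{Claim}{0}
\begin{Claim}
$W\le Q$.
\end{Claim}
\begin{proof}
Let $X\le S$ be elementary abelian of order at least $m(S)/p$. Since $|C_X(W)W|\le m(S)$, we have $|W:C_W(X)|\le p|X:C_X(W)|$. So $X$ centralizes $W$ by Theorem~\ref{off}(a).

Take $E\in\A(S)$. Then $W\le E$. Suppose that $W\not\le Q$. There is a subgroup $E_0$ of index $p$ in $E$, containing $E\cap Q$, such that $W$ does not centralize $L/Q=C_{F(H/Q)}(E_0)$. For $g\in L$ we have $E_0^g\le QE_0\le S$, so $E_0^g$ centralizes $W$. Hence $\gen{W^L}$ centralizes $W_0=\gen{(W\cap Q)^L}$. It also centralizes $Q/W_0$, because $[Q,W]\le W\cap Q$. Thus $\gen{W^L}$ is a $p$-group, and $W$ centralizes the $p'$-group $L/Q$ after all.
\end{proof}

Put $V=\gen{W^H}\le Q$, and note that $V$ is $A$-invariant. For $g\in H$, the groups $W$ and $W^g$ normalize each other. Replacing $g$ by $g^{-1}$ if necessary, $|W:C_W(W^g)|\le|W^g:C_{W^g}(W)|$. So they commute by Theorem~\ref{off}(a), and $V$ is elementary abelian.

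\begin{Claim}
$J$ centralizes $V$.
\end{Claim}
\begin{proof}
If not, Thompson's Replacement Theorem gives $E\in\A(S)$ with $[V,E]\ne1$ and $[V,E,E]=1$. Let $\widetilde V$ be the direct sum of the composition factors of $V$ under $\Aut_H(Q)A$. Then $C_H(\widetilde V)/C_H(V)=O_p(H/C_H(V))$, and by (H1) Theorem~\ref{off} applies to $H/C_H(\widetilde V)$ and $\widetilde V$. Put
\[
E_0=C_E(\widetilde V),\qquad e=|E:E_0|,\qquad e_0=|E_0:C_E(V)|.
\]
Let $W_1,\dots,W_n$ be the $H$-conjugates of $W$ and put $E_i=C_{E_{i-1}}(W_i)$. Every $H$-conjugate of $E_0$ acts on $V$ as a subgroup of $S$ does. Hence $E_0$ normalizes each $W_i$, and Theorem~\ref{off}(b), applied to $G_1$, yields
\[
|C_V(E_i):C_V(E_{i-1})|\ge|W_i:C_{W_i}(E_{i-1})|\ge|E_{i-1}:E_i|^2.
\]
Multiplying these inequalities and using $E\in\A(S)$, we get
\[
e_0^2\le|V:C_V(E_0)|\le|V:C_V(E)|\le ee_0.
\]
So $e_0\le e$, whence $e>1$ and $|\widetilde V:C_{\widetilde V}(E)|\le e^2$. This contradicts Theorem~\ref{off}(b).
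\end{proof}

The Frattini Argument gives $H=C_H(V)N_H(J)$. Both factors normalize $W$, so $W\unlhd H$.
\end{proof}

\section{Pushing up}\label{push}

No assumption on fixed points is made in this section.

\begin{Theorem}\label{pu}
Let $\F$ be a saturated fusion system over the $p$-group $S$, and let $A$ be a $p'$-group of odd order acting on $\F$. Suppose that $\M\ne\F$ is a saturated subsystem over $S$ containing $N_\F(U)$ for every $A$-invariant $1\ne U\unlhd S$.

Then there are a power $q$ of $p$, an elementary abelian subgroup $V\le S$ and a group $K\le\Aut_\F(Q)$, where $Q=C_S(V)$, such that $V=[Q,K]$ and $K$ acts on $V/C_V(K)$ as $O^p(\SL_2(q))$ acts on its natural module. They may be chosen so that:
\begin{enumerate}
\item[(a)] If $q>2$, there are an $A$-invariant elementary abelian subgroup $U\le Q$ and an element $\lambda\in N_K(U)$ of order $q-1$ such that $[U,\lambda]$ has order $q$ and $\gen\lambda$ is transitive on its nonidentity elements.
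\item[(b)] If $p=2$ then $\gen{V^A}$ is elementary abelian.
\end{enumerate}
\end{Theorem}

\begin{proof}
Put $Z_0=\Omega(S)$. Call $U\le S$ \emph{bad} if $\Aut_\F(U)\ne\Aut_\M(U)$. Bad subgroups exist by Alperin's Fusion Theorem, and no $A$-invariant normal subgroup of $S$ is bad.

\setcounter{Claim}{0}
\begin{Claim}\label{c1}
Let $Z_0\le U\le S$ and $\varphi\in\Hom_\F(U,S)$. If $\varphi|_{Z_0}$ lies in $\M$ then so does $\varphi$.
\end{Claim}
\begin{proof}
As $Z_0$ is fully centralized in $\M$, the inverse of $\varphi|_{Z_0}$ extends to an $\M$-morphism $\psi$ on $C_S(Z_0\varphi)\ge U\varphi$. Then $\varphi\psi$ lies in $N_\F(Z_0)\le\M$.
\end{proof}

Choose a bad subgroup $Q$, with $T=N_S(Q)$, so as to maximize in turn:
\begin{enumerate}
\item[(i)] $T$ with respect to $\preceq$;
\item[(ii)] the number of members of $\A(T)$ contained in $Q$;
\item[(iii)] $|T|$;
\item[(iv)] $|Q|$.
\end{enumerate}
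Suppose that $U$ is bad, is normalized by $T$ and contains every member of $\A(T)$ that lies in $Q$. Then
\begin{equation}\tag{1}
N_S(U)=T\quad\text{and}\quad|U|\le|Q|.
\end{equation}

\begin{Claim}
$Q$ is fully normalized and centric in $\F$.
\end{Claim}
\begin{proof}
Choose $\varphi\in\Hom_\F(T,S)$ with $Q\varphi$ fully normalized. If $\varphi$ is not in $\M$ then, by Alperin's Fusion Theorem, some bad subgroup contains a conjugate of $T$. It is proper in $S$, and hence in its normalizer, contrary to (i)--(iii). So $\varphi$ is in $\M$ and $Q\varphi$ is bad. Now (i)--(iii) give $N_S(Q\varphi)=T\varphi$, so $Q$ is fully normalized. Each $\F$-automorphism of $Q$ extends to $QC_S(Q)$. This subgroup is therefore bad, and (1) gives $C_S(Q)\le Q$.
\end{proof}

Let $H$ be a model for $N_\F(Q)$. Let $H_0$ consist of the elements of $H$ that induce $\M$-automorphisms on $Q$. Then $T\le H_0<H$. By Claim~\ref{c1}, $C_H(Z_0)\le H_0$ and
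\begin{equation}\tag{2}
\text{if $Z_0\le U\le T$ and $N_H(U)\not\le H_0$, then $U$ is bad.}
\end{equation}
Choose $L\le H$ minimal subject to $T\le L\not\le H_0$. Then $L$ has characteristic $p$, and $L\cap H_0$ is the only maximal subgroup of $L$ containing $T$. By (1) and (2), $N_L(U)\le H_0$ whenever $Q<U\unlhd T$. So $O_p(L)=Q$, and the Frattini Argument gives
\begin{equation}\tag{3}
\text{if $N\unlhd L$, then $L=NT$ or $N\cap T\le Q$.}
\end{equation}

\begin{Claim}\label{c3}
If $C$ is characteristic in $B(T)$ and normal in $L$, then $O^p(L)$ centralizes $C$.
\end{Claim}
\begin{proof}
Suppose not. If $B(T)=B(S)$ then $N_\F(C)\le\M$, so $L\le H_0$. Hence $B(T)\ne B(S)$. By (3), $C_T(C)\le Q$. As $Q$ normalizes $C_S(C)$ and $T=N_S(Q)$, it follows that $C_S(C)\le Q$. Then $CC_S(C)$ is normal in $L$ and contains $Z_0$, so it is bad. But it is normalized by $N_S(B(T))\succ T$, contrary to (i).
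\end{proof}

Put $Y=\Omega(Q)$ and $\br L=L/C_L(Y)$. Since $L$ does not centralize $Z_0$, (3) shows that $C_T(Y)=Q$ and that $\Omega(T)$ is not normal in $L$. By Claim~\ref{c3}, neither is $B(T)$.

\begin{Claim}\label{c4}
$\br L=E\br T$, where $E=\br{\gen{J(T)^L}}\cong\SL_2(q)$ and $Y/C_Y(E)$ is natural. Each $X\in\A(T)$ not contained in $Q$ satisfies $\br X=\br T\cap E$ and $|Y:C_Y(X)|=q$.
\end{Claim}
\begin{proof}
We use the notation of Theorem~\ref{minpar}. If $E_1\cong\SL_2(q)$, put $E=E_1$. Otherwise $E_1$ is symmetric of degree at least $5$. Then let $\infty$ be the fixed point of $\br T\cap E_1$, choose a transposition $(i\,j)\in\br T\cap E_1$, and put $E=\Sym(\{i,j,\infty\})$ and $q=2$. In both cases $\br L=\gen{E,\br T}$ by (3). Put $V=[Y,O^p(E)]$.

Let $X\in\A(T)$, so that $|Y:C_Y(X)|\le|\br X|$. Let $X_k$ be the projection of $\br X$ to $E_k$. The fixed space of $X_k$ on the natural module has index at least $|X_k|$. For $\SL_2(q)$, equality requires $X_k$ to be trivial or Sylow. For a symmetric group the index is $\prod2^{|O|-1}$, while $|X_k|\le\prod|O|$, the products being over the orbits $O$ of $X_k$. So here equality requires $X_k$ to be generated by transpositions. We conclude that $|Y:C_Y(X)|=|\br X|$ and that $\br X$ is the direct product of some of the groups $\br T\cap E^t$, $t\in T$. In particular, $C_X(V)V\in\A(T)$.

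Now $B(T)$ centralizes $C_V(J(T))$, so it normalizes $E$ and $V$. The image of $P=C_T(V)$ centralizes $E$, so by the Frattini Argument $N_L(P)$ covers $E$. Hence $P$ is bad, and $B(T)\le N_S(P)$. By (i) and (ii), each member of $\A(T)$ in $P$ lies in $Q$. If $E^t\ne E$ for some $t\in T$, choose $X\in\A(T)$ nontrivial on $V^t$. Then $C_X(V)V$ lies in $P$ but not in $Q$. So $T$ normalizes $E$, and the claim follows.
\end{proof}

Keep $V=[Y,O^p(E)]$, and put
\[
V_0=C_V(E),\qquad D=J(T)Q,\qquad Z=C_V(D).
\]
By (3), $T/Q$ is faithful on $V/V_0$. The following facts are now immediate.
\begin{itemize}
\item $C_S(V)=Q$ and $N_S(V)=T$.
\item $\A(Q)\subseteq\A(T)$. Also $N_S(J(Q))=T$, by (1) and (2).
\item $|V:Z|=|Z:V_0|=q$, and $V_0=1$ if $p$ is odd or $q=2$.
\item If $u\in D\setminus Q$ then $[V,u]V_0=Z$, and $[v,u]\notin V_0$ for all $v\in V\setminus Z$.
\item $T/D$ acts faithfully on $Z/V_0$, as a group of field automorphisms.
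\end{itemize}
The next step is Baumann's argument \cite{Bau}. Put $R=B(T)$. As $R$ centralizes $Z$, we have $RQ=D$. Choose $g\in L$ such that $L_1=\gen{R,R^g}$ maps onto $E$. Note that $L_1\not\le H_0$.

\begin{Claim}
$R$ is a Sylow $p$-subgroup of $L_1$, and $[Q,L_1]\le R\cap Q=O_p(L_1)$.
\end{Claim}
\begin{proof}
Put $Y_1=Y\Omega(J(T))\le\Omega(J(Q))$. For $X\in\A(T)$, the group $(X\cap Q)Y\in\A(Q)$ contains $\Omega(J(Q))$, so $X$ centralizes $\Omega(J(Q))/Y$. As $L=\gen{J(T)^L}T$, we obtain $Y_1\unlhd L$. Thus $R\cap Q=C_Q(Y_1)\unlhd L$, and $[Q,L_1]\le R\cap Q$.

Since $|Y_1:C_{Y_1}(R)|=q$, we have $|Y_1:C_{Y_1}(L_1)|\le q^2$, and so $Y_1=YC_{Y_1}(L_1)$. Hence $L_1\cap Q\le C_Q(Y_1)\le R$. The claim follows because $Q$ is the normal Sylow $p$-subgroup of $C_L(Y)$.
\end{proof}

\begin{Claim}
$[Q,O^p(L)]=V$.
\end{Claim}
\begin{proof}
Let $C$ be the largest characteristic subgroup of $R$ that is normal in $L$. By Claim~\ref{c3} and the previous claim, $L_1/C$ has characteristic $p$. A characteristic subgroup of $R$ properly containing $C$ is normalized by $T$ but not by $L$, so its normalizer in $L$ lies in $H_0$. Apply Theorem~\ref{cgt} to $L_1/C$. The inverse image $L_2$ of one of the subgroups it provides, say $G_1$, is not contained in $H_0$. Put $K_1=O^p(L_2)$. Then $K_1\not\le H_0$, so $\br{K_1}$ is a noncentral subnormal subgroup of $E$.

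Suppose that $G_1$ satisfies Theorem~\ref{cgt}(a). Then $K_1$ has just one noncentral chief factor on $Q$, and this occurs in $Y$. So $[Q,K_1]\le Y$. As $O^p(L)\le\gen{K_1^T}$, the claim holds.

Suppose that $G_1$ satisfies Theorem~\ref{cgt}(b). Then $\br{K_1}=O^3(E)$ is nonabelian, so $G_1\unlhd L_1/C$ and $3^n=q$. Put $P=O_3(G_1)$, $R_1=R/C$ and $Q_1=(R\cap Q)/C$, and identify $V$ with its image in $R_1$. Then $Q_1=C_{R_1}(V)$ and $Z(P)=V\times\Phi(P)$. Elements of $R_1\setminus Q_1$ act nontrivially on $P/Z(P)$. On the other hand, $Q_1$ centralizes $P/Z(P)$, hence also $P'$ and $Z(P)$. Each $u\in Q_1$ commutes with the action of $G_1$ on $P/\Phi(P)$, so
\begin{equation}\tag{4}
[P,u]\le\Phi(P)\quad\text{or}\quad|[P,u]|\ge q^2.
\end{equation}

Let $\gamma$ be an automorphism of $R_1$ of odd order. Write $P_2,V_2,Z_2,Q_2$ for the images of $P,V,Z,Q_1$. We show that $P_2\le Q_1$. Suppose not. If $[V,V_2]\ne1$ then $Z=[V,V_2]=Z_2$, so $[P,V_2]\le Z(P)$ although $V_2\not\le Q_1$. Hence $[V,V_2]=1$. If $P\le Q_2$ then $[P,P_2]\le P\cap Z(P_2)\le P\cap Z(Q_2)\le Z(P)$, which is also impossible. So $P\not\le Q_2$.

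Now $[P,V_2]=Z_2$ has order $q$, so (4) gives $Z_2=\Phi(P)$. Symmetrically, $Z=\Phi(P_2)$. Thus $\gamma$ interchanges the distinct subgroups $Z$ and $\Phi(P)$, contrary to its odd order.

Let $P^*$ be the inverse image of $P$ in $R$, so $[Q,K_1]\le P^*$. Let $\Gamma\le SA$ normalize $R$. Then $\Gamma$ has odd order, so $U=\gen{(P^*)^\Gamma}Z_0$ lies in $Q$. Hence $K_1$ normalizes $U$, and $U$ is bad. Taking $\Gamma=N_S(R)$ gives $R=B(S)$, by (i). Taking $\Gamma=SA$ then gives a bad $A$-invariant normal subgroup of $S$, a contradiction.
\end{proof}

Let $K$ be the group induced by $O^p(L)$ on $Q$. The kernel of its action on $V/V_0$ is a $p$-group. For $k\in K$ the map $x\mapsto[x,k]$ is a homomorphism $Q\to V$, so
\begin{equation}\tag{5}
[\Phi(Q),K]=1.
\end{equation}
It remains to establish (a) and (b).

\begin{Claim}\label{c7}
If $p$ is odd or $q=2$, then $\gen{V^{SA}}$ centralizes $Z$.
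\end{Claim}
\begin{proof}
Suppose that $T\le X\le S$ and that $\gen{V^X}$ centralizes $Z$, as is the case for $X=T$. Then $N=\gen{Z^X}$ is an abelian normal subgroup of $X$ centralized by $V$. Let $\gamma\in SA$ normalize $X$. We show that $V$ centralizes $N^\gamma$.

If not, then $N^\gamma\not\le Q$ and there exists $u\in(N^\gamma\cap T)\setminus Q$. As $[V,u]\le N^\gamma$, the action of $u$ on $V$ is quadratic. For odd $p$ this prevents $u$ from inducing a nontrivial field automorphism, and for $q=2$ there are none. So $u\in D$ and $Z=[V,u]\le N^\gamma$. Then $N\le N^\gamma$, so $N^\gamma=N$ is centralized by $V$ after all.

It follows that $X$ may be replaced by $N_S(X)$. Eventually $X=S$, and then $\gamma$ is an arbitrary element of $SA$.
\end{proof}

\emph{The case that $p$ is odd.} A $p'$-element of $C_L(V)$ centralizes $Q$, so $C_L(V)=Q$. Hence $L$ contains an involution $t$ that inverts $V$, and $\gen tQ\unlhd L$. Then $Q=V\times C_Q(t)$ and $L=C_L(t)V$. So $C_Q(t)$ is normal in $L$ and is centralized by $K$.

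If $\gen{V^{SA}}\le Q$ then $L$ normalizes this $A$-invariant normal subgroup of $S$, and $L\le H_0$. Thus $\gen{V^{SA}}$ contains an element $u\in T\setminus Q$. By Claim~\ref{c7}, $u\in D$, and $U=\gen{Z^{SA}}$ is an elementary abelian subgroup of $C_Q(u)\le Z\times C_Q(t)$. So $U=Z\times C_U(K)$. Any $\lambda\in K$ of order $q-1$ that normalizes $Z$ satisfies (a).

\medskip
From now on $p=2$.

\begin{Claim}\label{c8}
Let $\gamma\in SA$ normalize $J(T)$, and suppose that $[V,V^\gamma]\ne1$. Then every involution of $D\cap D^\gamma$ lies in $Q\cup Q^\gamma$. Moreover, $\A(Q)^\gamma=\A(T)\setminus\A(Q)$, and $\gamma$ has even order.
\end{Claim}
\begin{proof}
Both $V$ and $V^\gamma$ lie in $J(T)\le D\cap D^\gamma$. So $C_V(V^\gamma)=Z$ has index $q$ in $V$, whence $D^\gamma=VQ^\gamma$. Likewise $D=V^\gamma Q$. Any $u\in D\cap D^\gamma$ may therefore be written $u=cvw$ with $c\in Q\cap Q^\gamma$, $v\in V$ and $w\in V^\gamma$. If $u\notin Q\cup Q^\gamma$ then $w\notin Q$ and $v\notin Z$, so $K$ does not centralize $[v,w]$. By (5), $u^2=c^2[v,w]\ne1$.

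Hence each member of $\A(T)$ lies in $Q$ or in $Q^\gamma$. It cannot lie in both, for it would then contain $V$ and $V^\gamma$. So $\gamma$ interchanges $\A(Q)$ with its complement.
\end{proof}

\emph{The case that $p=2$ and $q>2$.} We show that $J(T)=J(S)$. If not, choose $X\in\A(N_S(J(T)))$ with $X\not\le J(T)$. If $\gen{V^X}$ is abelian then $\gen{V^X}Z_0$ lies between $V$ and $Q$, so it is bad. It is normalized by $J(T)X\succ T$, contrary to (i).

Since $N_S(J(Q))=T$, distinct $X$-conjugates of $V$ correspond to distinct conjugates of $\A(Q)$. So by Claim~\ref{c8}, each $X$-conjugate of $V$ fails to commute with exactly one other. List these pairs as $V_1,V_1',\dots,V_l,V_l'$, with $V_1=V$. Put $X_0=X\cap T$ and $X_1=X\cap D$. Then $|X:X_0|=2l$ and $|X_0:X_1|\le2$. By Claim~\ref{c8}, each element of $X_1$ centralizes $V_1$ or $V_1'$. As $X$ is abelian, $X_1$ centralizes all $2l$ conjugates.

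Put $N=V_1\cdots V_l$ and $N_0=C_N(V_1'\cdots V_l')$. Then $|N:N_0|\ge q^l$, and $N_0$ contains both $Z$ and $X_1\cap N$. If $X_0\ne X_1$ then $X$ does not centralize $Z$, so $X_1\cap N<N_0$. Since $X_1N$ is an elementary abelian subgroup of $T$, in either case we obtain
\[
m(T)\ge|X_1N|\ge q^l|X_0|=\frac{q^l}{2l}|X|\ge\frac{q^l}{2l}\,m(T).
\]
This is impossible for $q\ge4$. Hence $J(T)=J(S)$.

Now $A$ normalizes $J(T)$ and has odd order, so Claim~\ref{c8} gives (b). For (a), put $U=\Omega(J(T))\le Q$. Let $\lambda\in K$ have order $q-1$ and be induced by an element of $N_L(D)$. Then $\lambda$ normalizes $U$, and $[U,\lambda]\le U\cap V=Z$. So $[U,\lambda]=[Z,\lambda]$ is as required.

\medskip
\emph{The case that $q=2$.} Write $Z=\gen z$ and $G=C_S(z)$. By Claim~\ref{c7}, all $SA$-conjugates of $V$ lie in $G$. Suppose that $G=T$, and let $a\in A$. Then $[V,V^a]\le Z\cap Z^a$. If this is nontrivial then $a$ normalizes $T$, contrary to Claim~\ref{c8}. So we may assume that $G>T$.

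For $v\in V\setminus Z$ we have $C_G(v)=Q$, and $z\notin\Phi(Q)$ by (5). We show that if $T\le X\le G$, then $\gen{V^X}$ belongs to the set $\mathcal D$ of Lemma~\ref{dih} for $X$ and $n=|X:Q|$, with $v$ as a reflection. This holds for $X=T$. Suppose that it holds for $X$, and let $X$ have index $2$ in $X\gen y\le G$. Since $N_S(Q)\le X$, the subgroups $Q$ and $Q^y$ are not conjugate in $X$. Thus $\gen{V^X}\not\sim\gen{V^X}^y$, and Lemma~\ref{dih}(a) gives the assertion for $X\gen y$.

In particular, $P=\gen{V^G}$ is dihedral of order at least $8$, with center $Z$. Put $A_0=C_A(z)$. As $|A_0|$ is odd, Lemma~\ref{dih}(b) shows that $A_0$ stabilizes the $G$-class of $Q$. By Glauberman's Lemma we may replace $V,Q,K$ by $G$-conjugates so that $A_0$ normalizes $Q$. Then $V^a\le Q$ commutes with $V$ for all $a\in A_0$.

Finally, let $a\in A\setminus A_0$. By Claim~\ref{c7}, $P$ and $P^a$ normalize each other and $P^a$ centralizes $z$. If $P\cap P^a\ne1$ then $z\in P^a$, so $z\in Z(P^a)=\gen{z^a}$, which is false. Hence $[P,P^a]=1$. This proves (b).
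\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{B}]
It is enough to show that $\F$ is solvable. Indeed, $\F$ then has a model $H$, and $H/Z(O_p(H))\cong\Aut_\F(O_p(\F))$ is solvable by (H2). Choose a nonsolvable $\F$ satisfying the hypotheses, with $|S|$ minimal and then with as few morphisms as possible.

Put $N=O_p(\F)$. The action of $A$ on $\F/N$ is coprime and satisfies (H2). To check (H1), let $P/N\le C_{S/N}(A)$. Then $A$ centralizes $\Aut_{\F/N}(P/N)$, so a $p'$-element of this group lifts to a $p'$-element of $C_{\Aut_\F(P)}(A)$. By (H1) the lift centralizes $C_P(A)$, which covers $P/N$. So $\F/N$ satisfies (H1), and minimality forces $N=1$.

Suppose that $|A|$ is even. Then $p$ is odd and all the groups $\Aut_\F(P)$ have odd order, so $\F$ is $\operatorname{Qd}(p)$-free. The $ZJ$-Theorem of Kessar and Linckelmann \cite{KL} says that such a system over $S\ne1$ has a nontrivial normal subgroup. Hence $|A|$ is odd.

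If $1\ne U\unlhd S$ is $A$-invariant, then $N_\F(U)$ is a proper saturated subsystem that inherits the hypotheses. So it is solvable, and hence constrained. Let $W$ be given by Theorem~\ref{W}. Then Theorem~\ref{pu} applies with $\M=N_\F(W)$, and we adopt its notation. As $q^2-1$ divides $|K|$, it is coprime to $|A|$. By (H1), Hypothesis~\ref{hyp} holds for $\Aut_\F(U)$ acting on $U$ whenever $U\le S$ is elementary abelian and $A$-invariant.

If $p$ is odd or $q=8$, then Theorem~\ref{pu}(a) contradicts Corollary~\ref{tori}(a). Otherwise put $U=\gen{V^A}$. By Theorem~\ref{pu}(b), $U$ is elementary abelian and $V\le U\le Q$, so $K$ normalizes $U$. An element $x\in K$ of order $q+1$ is irreducible on $[U,x]=[V,x]$, which has order $q^2$. This contradicts Corollary~\ref{tori}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $G$ be a counterexample of least order. The hypothesis passes to $A$-invariant subgroups and quotients. So $G$ is a direct product of nonabelian simple groups permuted transitively by $A$. If $G_1$ is one of these, then $C_G(A)\cong C_{G_1}(N_A(G_1))$. Hence $G$ is simple, and it has even order by \cite{FT}.

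Let $S$ be an $A$-invariant Sylow $2$-subgroup of $G$ and put $\F=\F_S(G)$. If $P\le C_S(A)$, then $N_G(P)/C_G(P)$ is centralized by $A$. It is therefore covered by a subgroup of $C_G(A)$, and so is a $2$-group. If $1\ne P\le S$ is $A$-invariant, then $N_G(P)$ is solvable by minimality. Thus (H1) and (H2) hold. By Theorem~\ref{B}, $O_2(\F)\ne1$, so $S$ has a nontrivial abelian subgroup that is strongly closed in $G$. Goldschmidt's theorem \cite{Gol} leaves two possibilities.

The first is that $G$ is $\operatorname{L}_2(q)$ with $q\equiv3,5\bmod8$, or is of Janko--Ree type. Then $S$ is elementary abelian of order $4$ or $8$, and $\Aut_\F(S)$ has order $3$ or $21$ respectively. By coprimeness $A$ centralizes $S$, contrary to (H1).

The second is that $G$ is $\operatorname{L}_2(2^n)$, $\operatorname{Sz}(2^n)$ or $\operatorname{U}_3(2^n)$. Here distinct Sylow $2$-subgroups intersect trivially, $G$ permutes them doubly transitively, and the normalizer of each is transitive on its involutions. By Glauberman's Lemma, $A$ normalizes two distinct Sylow $2$-subgroups and fixes an involution in each. These involutions lie in no common $2$-subgroup, yet $C_G(A)$ has a normal Sylow $2$-subgroup. This is the final contradiction.
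\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $A$ be the acting group and $S$ the underlying $p$-group. If $P\le C_S(A)$ then $A$ centralizes $P\rtimes\Aut_\F(P)$. This group is therefore nilpotent, and so $\Aut_\F(P)$ is a $p$-group. If $P\le S$ is $A$-invariant then $C_{\Aut_\F(P)}(A)$ is nilpotent, so $\Aut_\F(P)$ is solvable by Theorem~\ref{C}. Thus (H1) and (H2) hold, and Theorem~\ref{B} gives the conclusion.
\end{proof}

\end{document}
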